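\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[all]{xy}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem*{introcor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}

\newcommand{\oO}{\mathcal{O}}
\newcommand{\oP}{\mathcal{P}}
\newcommand{\oQ}{\mathcal{Q}}
\newcommand{\oV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\bP}{\mathbb{P}}
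\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\Mult}{\mathbf{Mult}}
\newcommand{\SpG}{\mathbf{Sp}_G}
\newcommand{\KS}{\bK^{\Sigma}}
\newcommand{\PS}{\mathsf{P}_{\Sigma}}
\newcommand{\sma}{\wedge}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\ob}{Ob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\diag}{diag}

\title[Multiplicative $K$-theory models all connective ring $G$-spectra]{Multiplicative equivariant $K$-theory models all connective ring $G$-spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group. We prove that equivariant $K$-theory is an equivalence of multiplicative homotopy theories. For every $\Sigma$-free operad $\oQ$ of $G$-categories, a symmetric $K$-theory multifunctor identifies $\oQ$-algebras in genuine permutative $G$-categories, up to stable equivalence, with connective $\oQ$-algebras in orthogonal $G$-spectra. In particular, every connective commutative ring $G$-spectrum, with its norms, is the $K$-theory of a genuine bipermutative $G$-category. The proof uses a Barratt-Priddy-Quillen theorem that respects all such multiplicative structures. The freeness hypothesis cannot be dropped, but every simplicial $G$-operad can be replaced by one that satisfies it.
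\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Algebraic $K$-theory turns a category with a coherent addition into a connective spectrum. Thomason \cite{Th95} proved that every connective spectrum arises in this way, and that $K$-theory becomes an equivalence once stable equivalences are inverted; Mandell \cite{Man} gave a second proof. When the category also has a coherent multiplication, its $K$-theory is a structured ring spectrum \cite{EM1}. One then wants to know which ring spectra, and which maps between them, come from categories. We answer this question for genuine $G$-spectra, where $G$ is a finite group.

Our starting point is the work of Guillou, May, Merling, and Osorno \cite{GMMO}. For a chaotic $E_\infty$ $G$-operad $\oO$, they construct a multicategory $\Mult(\oO)$ of $\oO$-algebras and a nonsymmetric $K$-theory multifunctor from it to the category $\SpG$ of orthogonal $G$-spectra. They also prove that the equivariant Barratt-Priddy-Quillen (BPQ) equivalence is lax monoidal. Yau \cite{Yau} has since constructed an enriched symmetric multifunctor, so that $K$-theory is known to \emph{preserve} algebras over any operad of $G$-categories.

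Converse results are known additively. Lenz \cite{Lenz} proved the analogue of Thomason's theorem for genuine symmetric monoidal $G$-categories. Calle, Chan, and P\'eroux \cite{CCP} proved one for symmetric monoidal Mackey functors. Nonequivariantly, the Elmendorf-Mandell multifunctor is an equivalence on underlying homotopy theories \cite{JY2}, and Mandell's inverse functor is multiplicative in weakened senses \cite{Elm,JY1,Manco}. As far as we know, these results have not led to an equivalence for $E_\infty$ rings, even when $G$ is trivial.

Throughout, $\oO$ is a reduced chaotic $E_\infty$ $G$-operad of small $G$-categories. The main example is the equivariant Barratt-Eccles operad $\oP_G$ of \cite{GM}, whose algebras are the genuine permutative $G$-categories. Addition is parametrized by $\oO$. Multiplication is parametrized by a second operad $\oQ$ of $G$-categories, which may have many colors. We say that $\oQ$ is \emph{$\Sigma$-free} if $\Sigma_n$ acts freely on the objects of $\oQ(n)$ for all $n$.

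\begin{introthm}\label{A}
There is a symmetric multifunctor $\bK_G\colon\Mult(\oO)\to\SpG$, enriched in $G$-spaces and equipped with a natural group completion $BA\to\Omega^\infty\bK_GA$, that has the following property. For every $\Sigma$-free operad $\oQ$ of $G$-categories, $\bK_G$ induces an equivalence of $\infty$-categories
\[
\{\oQ\text{-algebras in }\Mult(\oO)\}[\mathrm{st}^{-1}]\ \xrightarrow{\ \simeq\ }\ \{B\oQ\text{-algebras in }\SpG\}[\mathrm{st}^{-1}]_{\geq0}.
\]
Here $\mathrm{st}$ denotes the stable equivalences, and $\geq 0$ denotes the full subcategory of connective algebras. Moreover, every connective $B\oQ$-algebra is equivalent to $\bK_GA$ for some $A$ such that $BA\to\Omega^\infty\bK_GA$ is a weak $G$-equivalence.
\end{introthm}

The existence of a multifunctor as in the first sentence is Yau's theorem. Our model is a variant of the construction of Elmendorf and Mandell \cite{EM2}, and its underlying functor is equivalent to that of \cite{GMMO} (Remark~\ref{compare}). The new assertion is the equivalence. It applies to associative rings, pairs of a ring and a module, enriched categories, and diagrams of these. When $\oQ$ is trivial and $\oO=\oP_G$, it recovers the result of Lenz.

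Call a $\oP_G$-algebra in $\Mult(\oP_G)$ a \emph{genuine bipermutative $G$-category}. For trivial $G$, these are the bipermutative categories of \cite{EM1} with invertible distributivity maps.

\begin{introcor}
Genuine bipermutative $G$-categories model the homotopy theory of connective commutative orthogonal ring $G$-spectra. In particular, every connective $E_\infty$ ring spectrum is the $K$-theory of a bipermutative category.
\end{introcor}

The free $\oO$-algebra multifunctor $\bO_+$ of \cite{GMMO} is not symmetric, so their BPQ theorem does not address commutativity or norms. The next result does, and it is an ingredient in the proof of Theorem~\ref{A}.

\begin{introthm}\label{B}
Let $\oQ$ be $\Sigma$-free and let $X$ be a $\oQ$-algebra in $G$-categories. Naturally in $X$, there are a $G$-equivalence of $\oQ$-algebras $X^\flat\to X$, a $\oQ$-algebra $\bE X^\flat$ in $\Mult(\oO)$ whose underlying $\oO$-algebra is $G$-equivalent to $\bO_+X$, and stable equivalences of $B\oQ$-algebras
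\[
\Sigma^\infty_{G+}BX\longleftarrow\Sigma^\infty_{G+}BX^\flat\longrightarrow\bK_G\bE X^\flat.
\]
\end{introthm}

Finally, the hypotheses on $\oQ$ are needed, but they exclude no kind of ring $G$-spectrum.

\begin{introthm}\label{C}
For every operad $\oV$ of $G$-simplicial sets there is a $\Sigma$-free operad $\oQ$ of $G$-categories such that $\oQ$-algebras in $\Mult(\oO)$ model the connective $|\oV|$-algebras in $\SpG$. On the other hand, the equivalence of Theorem~\ref{A} fails when $G$ is trivial and $\oQ$ is the commutativity operad.
\end{introthm}

\begin{rem}
The $\infty$-categorical theories of \cite{GGN,CHLL} describe connective ring spectra, and connective normed ring $G$-spectra, in terms of algebraic structure on spaces. Theorem~\ref{A} says that ordinary categories already suffice. For algebras with a single operadic structure and no distributivity, comparisons between categories and spaces are studied in \cite{FSV}. We do not compare the multiplicative structure of our model of $\bK_G$ with those of \cite{GMMO,Yau}.
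\end{rem}

\subsection{A road map}
Write $\sA$ for the source category in Theorem~\ref{A} and $\sD_{\geq0}$ for the target $\infty$-category. The proof follows the diagram
\[
\xymatrix{
\sS & \sA\ar[l]_-{U}\ar[rr]^-{\bK_G} & & \sD_{\geq0}\\
 & \sA_s\ar[u]\ar[r]_-{\mathrm{const}} & s\sA_s\ar[r]_-{y} & \PS(\sT).\ar[u]_-{L}
}
\]
Here $\sA_s\subset\sA$ is the subcategory of additively strict maps, and $s$ denotes simplicial objects. The category $\sS$ consists of $\oQ$-algebras in $G$-multicategories that have sums. The category $\sT\subset\sA_s$ consists of finitely generated free objects.

Section~\ref{sec:prelim} sets up the framework, and Section~\ref{sec:K} constructs $\bK_G$. In Section~\ref{sec:env} we construct free objects, prove Theorem~\ref{B}, and show that $\sA_s$, $\sA$, and $\sS$ have the same homotopy theory. In Section~\ref{sec:real} we replace simplicial objects by constant ones. In Section~\ref{sec:equiv} we show that $y$ and $L$ are localizations, which proves Theorem~\ref{A}. Theorem~\ref{C} and the corollary are proven in Section~\ref{sec:operads}. Two verifications by standard methods are deferred to Section~\ref{sec:deferred}.

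\section{Preliminaries on multicategories and $G$-spectra}\label{sec:prelim}

We first restate the definition of $\Mult(\oO)$ in a form that makes its coherence axioms automatic. We then collect the facts about $G$-spectra that we use.

Multicategories are symmetric, and we index the inputs of an arrow by an arbitrary finite set. A $G$-multicategory is a small multicategory with an action of $G$. For such an $M$, the symbols $M^H$ and $NM$ refer to the fixed points and nerve of its underlying category. We regard a category as a multicategory with only unary arrows.

An operad has a set of colors on which $G$ acts trivially, and $\oQ(n)$ is the disjoint union of its categories of $n$-ary operations. Algebras and their generating objects are families indexed by the colors. We usually suppress the colors; statements are then meant for each color. A \emph{graph subgroup} of $G\times\Lambda$ is the graph of a homomorphism $H\to\Lambda$ with $H\leq G$. We fix a countable $G$-set $\cU$ containing infinitely many copies of each orbit. Localizations are $\infty$-categorical.

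\subsection{Multilinear maps and sums}
A \emph{$k$-linear map} $f\colon(M_1,\dots,M_k)\to M$ assigns an object $f(a_1,\dots,a_k)$ to each tuple of objects. To arrows $\phi_i\colon(a_{i,s})_{s\in S_i}\to b_i$ it assigns an arrow
\[
f(\phi_1,\dots,\phi_k)\colon\big(f(a_{1,s_1},\dots,a_{k,s_k})\big)_{s\in\prod S_i}\longrightarrow f(b_1,\dots,b_k),
\]
compatibly with reindexing, identities, and composition. Equivalently, $f$ is a multifunctor in each variable and satisfies the Boardman-Vogt interchange law for each pair of variables; see \cite{EM2}. A $0$-linear map is an object. A transformation $f\Rightarrow f'$ consists of unary arrows $f(a_1,\dots,a_k)\to f'(a_1,\dots,a_k)$ that commute with the arrows above.

Thus $G$-multicategories are the objects of a multicategory $\bM$ enriched in $G$-categories, where $G$ acts on multilinear maps by conjugation. As in \cite{Yau}, we enrich $\Mult(\oO)$ in the same way. The multimorphisms of \cite{GMMO} are the $G$-fixed ones.

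\begin{defn}
An arrow $u\colon(a_s)_{s\in S}\to a$ of $M$ is a \emph{sum} if composition with $u$ is a bijection
\[
M\big(a,(b_r);c\big)\longrightarrow M\big((a_s),(b_r);c\big)
\]
for all $(b_r)$ and $c$. We say that $M$ is \emph{summable} if, for every $H\leq G$ and finite $H$-set $S$, every family with $ha_s=a_{hs}$ has an $H$-fixed sum.
\end{defn}

Sums are closed under composition and are unique up to unique isomorphism.

An $\oO$-algebra $(A,\theta)$ has an underlying $G$-multicategory $UA$. An arrow $(a_s)_{s\in S}\to b$ is a family of morphisms $\theta(x;(a_s))\to b$, one for each $x\in\oO(S)$, compatible with the morphisms of $\oO(S)$. Since $\oO(S)$ is chaotic, the family is freely determined by any one of its members. Let $u_x\colon(a_s)\to\theta(x;(a_s))$ be the arrow whose $x$th member is the identity. It is a sum, $u_1$ is the identity, and
\[
u_{\gamma(x;(y_s))}=u_x\circ(u_{y_s}).
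\]
For empty $S$ we denote it by $z\colon(\,)\to0$. Since $\oO$ is $E_\infty$, $\oO(S)^H$ is nonempty for every finite $H$-set $S$. Hence $UA$ is summable.

\begin{lem}\label{U}
The construction $U$ is an enriched symmetric multifunctor $\Mult(\oO)\to\bM$. It identifies the $k$-ary morphisms of $\Mult(\oO)$ with the $k$-linear maps that preserve sums and $z$ in each variable. The strict $\oO$-maps are the multifunctors that preserve every $u_x$.
\end{lem}

The proof is in Section~\ref{sec:deferred}.

\begin{defn}
Let $\sS$ be the category of $\oQ$-algebras in $\bM$ whose underlying objects are summable. Its morphisms are the $G$-multifunctors that commute with the action. Let $\sA$ be the category of $\oQ$-algebras in $\Mult(\oO)$, and let $\sA_s\subset\sA$ be the subcategory of strict $\oO$-maps.

A map in any of these categories is a \emph{weak equivalence} if it induces weak equivalences on $N(-)^H$ for all $H$. For simplicial objects we use $\diag N(-)^H$.
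\end{defn}

\subsection{$G$-spectra and their algebras}
We work with $G$-symmetric spectra of simplicial sets, indexed on finite sets, with the stable equivalences for a complete universe. The following four facts are from Hausmann \cite[Sections 2--7]{Hau}.
\begin{enumerate}[(S1)]
\item A map is a \emph{flat cofibration} if its latching maps are monomorphisms, and it is \emph{positive} if it is also an isomorphism at level $\emptyset$. The positive flat cofibrations and the stable equivalences are part of a combinatorial simplicial model structure. Flat cofibrations are closed under pushout products, and they become monomorphisms after smashing with any spectrum.
\item A \emph{level equivalence} is a map that is a weak equivalence on $X(I)^H$ for all $H$ and all finite $H$-sets $I$. Level equivalences and $\pi_*$-isomorphisms are stable equivalences. Stable equivalences are preserved by wedges, filtered colimits, restriction, and induction. The quotient of a monomorphism is its homotopy cofiber.
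\item Smashing with a flat spectrum preserves stable equivalences. The norm $N_H^G$ preserves flat spectra and stable equivalences between them.
\item The forgetful functor $\bU$ from $\SpG$ preserves and reflects stable equivalences. Its left adjoint $\bP$ is strong symmetric monoidal, and $X\to\bU\bP X$ is a stable equivalence for flat $X$.
\end{enumerate}
We also use the theorem of Segal and Shimakawa \cite{Seg,Shim}, in the form given in \cite[Appendix B]{Sch}. A $\Gamma$-$G$-simplicial set $Y$ is \emph{special} if $Y(S_+)\to Y(\mathbf 1)^S$ is a weak $H$-equivalence for all $H$ and all finite $H$-sets $S$.
\begin{enumerate}
\item[(S5)] If $Y$ is special, then $V\mapsto|Y|(S^V)$ is a connective positive $\Omega$-$G$-spectrum. Hence the derived $H$-fixed points of its underlying symmetric spectrum $Y(\bS)$ form Segal's spectrum $Y^H(\bS)$, and $Y(\mathbf 1)^H\to\Omega^\infty Y^H(\bS)$ is a group completion.
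\end{enumerate}

For an operad $\oV$ of $G$-simplicial sets, let $\sD_\oV$ be the localization of the category of $\oV$-algebras in $G$-symmetric spectra at the stable equivalences. A map of operads with the same colors is a \emph{graph equivalence} if it is a weak equivalence on the fixed points of all graph subgroups of $G\times\Sigma_n$, for all $n$ and compatibly with the colors.

\begin{prop}\label{D}
Let $\oV$ be an operad of $G$-simplicial sets.
\begin{enumerate}[(i)]
\item The $\infty$-category $\sD_\oV$ is presentable, and the colimit in it of a simplicial algebra is the diagonal.
\item The forgetful functor from $\sD_\oV$ to families of $G$-spectra has a left adjoint. If $\oV$ is $\Sigma$-free, its value on a flat family $C$ is the point-set free algebra $\oV C$.
\item A graph equivalence $\oV\to\oV'$ induces an equivalence $\sD_{\oV'}\simeq\sD_\oV$.
\item The functor $\bU$ identifies $\sD_\oV$ with the localization of the category of $|\oV|$-algebras in $\SpG$.
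\end{enumerate}
\end{prop}

This proof is also in Section~\ref{sec:deferred}.

\section{From summable $G$-multicategories to $G$-spectra}\label{sec:K}

We define $\bK_G$ on all of $\bM$, following \cite{EM2}, and determine its homotopy type on summable objects. We then compute it on additively free objects.

\subsection{The symmetric multifunctor $\bK_G$}
Let $M_+$ be obtained from $M$ by adjoining a new object $0$. An arrow $(a_s)\to b$ with $b\neq0$ is an arrow of $M$ from the subfamily of nonzero $a_s$ to $b$. There is one arrow $(a_s)\to0$ if all $a_s$ are $0$, and there is none otherwise. A multilinear map $f$ extends to $f_+$ by taking the value $0$ whenever some argument is $0$. This makes $(-)_+$ an enriched symmetric multifunctor. If $M$ is summable, then so is $M_+$: a family of zeros has sum $0$, and for any other family we discard the zeros and sum in $M$.

For a finite based set $\bn$, let $D(\bn)$ be the multicategory whose objects are the subsets of $\bn\setminus0$, with one arrow $(T_s)\to T$ if $T$ is the disjoint union of the $T_s$, and none otherwise. It is contravariant in $\bn$ by taking inverse images.

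For a finite family $(\bn_i)_{i\in I}$, a \emph{system} is a multilinear map $y\colon(D(\bn_i))_{i\in I}\to M_+$ such that $y((T_i))=0$ whenever some $T_i$ is empty. Systems and their transformations form a $G$-category $JM((\bn_i))$, based at the zero system. Define
\[
\KS M(I)=\diag\big([p]\mapsto NJM((S^1_p)_{i\in I})\big).
\]
Composition, $(f;y_1,\dots,y_k)\mapsto f_+\circ(y_1,\dots,y_k)$, gives based $G$-maps
\[
N\bM(M_1,\dots,M_k;M)_+\sma\KS M_1(I_1)\sma\dots\sma\KS M_k(I_k)\longrightarrow\KS M(I_1\sqcup\dots\sqcup I_k).
\]
They are associative, unital, and compatible with permutations, because composition in $\bM$ is.

Let $*$ be the one-morphism category. Every $M$ has a tautological bilinear map $\lambda\colon(M,*)\to M$, and every multilinear map commutes with these. For a nonbase simplex $t=(t_i)$ of $S^I$, let $e_t$ be the system in $*_+$ that is nonzero at $(T_i)$ exactly when $t_i\in T_i$ for all $i$. The maps $t\mapsto e_t$ take concatenation to products. Therefore the structure maps $y\sma t\mapsto\lambda_+\circ(y,e_t)$ make $\KS M$ a $G$-symmetric spectrum, and the displayed maps are multilinear over the sphere spectrum.

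Thus $\KS$ is an enriched symmetric multifunctor, and so is $\bK_G=\bP\KS$. For an $\oO$-algebra $A$ we write $\bK_GA$ for $\bK_GUA$. On simplicial objects we apply $\KS$ degreewise and take the diagonal.

The inclusion $NM\subset NM_+=\KS M(\emptyset)$ gives a \emph{unit map}
\[
\Sigma^\infty_+NM\longrightarrow\KS M.
\]
It commutes with all multilinear maps and their transformations. It is therefore a map of $N\oQ$-algebras when $M$ is a $\oQ$-algebra.

\subsection{The homotopy type of $\bK_GM$}

\begin{lem}\label{flat}
The spectrum $\KS M$ is flat. Hence $\KS M\to\bU\bK_GM$ is a stable equivalence.
\end{lem}

\begin{proof}
Call a nonbase $p$-simplex $y$ of $\KS M(I)$ \emph{concentrated} in the direction $i$ if, for some $t_i\in S^1_p\setminus 0$, it is unchanged by precomposition in the $i$th variable with $T\mapsto T\cap\{t_i\}$. Then $t_i$ is unique, since $y$ is nonzero on some tuple with $T_i=\{t_i\}$ and is zero whenever $t_i\notin T_i$.

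Precompositions in different variables commute. It follows that $\KS M(I')\sma S^{I\setminus I'}\to\KS M(I)$ is injective, and that its image consists of the basepoint and the simplices concentrated in all directions outside $I'$. So the images for $I'$ and $I''$ intersect in the image for $I'\cap I''$. The latching object, which is the colimit over the proper subsets $I'$, is therefore the union of these images. The last statement is (S4).
\end{proof}

\begin{lem}\label{special}
Let $M$ be summable and let $H\leq G$.
\begin{enumerate}[(i)]
\item The inclusion $M^H\to(M_+)^H$ has a left adjoint.
\item Suppose that $H$ acts on $I$ and compatibly on the family $(\bn_i)$, and put $S=\prod_i(\bn_i\setminus0)$. Then evaluation at tuples of singletons, $JM((\bn_i))^H\to((M_+)^S)^H$, has a left adjoint.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), send $0$ to an $H$-fixed sum of the empty family in $M$.

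For (ii), let $(b_s)_{s\in S}$ be $H$-fixed. For each tuple $T=(T_i)$ choose a sum $(b_s)_{s\in\prod T_i}\to b_T$ in $M_+$. Take $b_T=0$ if the product is empty, and take the identity if it has one element. We can choose equivariantly: for one $T$ in each orbit take a sum fixed by its stabilizer, and transport it.

Given partitions of the $T_i$, there is a unique arrow from the sums over the blocks to $b_T$ that is compatible with the chosen sums. By uniqueness, these arrows make $T\mapsto b_T$ an $H$-fixed system. For any system $y$, morphisms $b_s\to y(s)$ extend uniquely to a transformation $b\to y$, by the universal property of each $b_T$. The extension is $H$-fixed if the given family is.
\end{proof}

\begin{thm}\label{K}
Let $M$ be a summable $G$-multicategory, or a simplicial object in such. The $\Gamma$-$G$-simplicial set $Y_M(\bn)=\diag NJM(\bn)$ is special, and there is a natural level equivalence $Y_M(\bS)\to\KS M$. Hence $\bK_GM$ is connective, the unit map induces group completions
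\[
\diag NM^H\longrightarrow\Omega^\infty(\bK_GM)^H,
\]
and $\bK_G$ takes weak equivalences to stable equivalences.
\end{thm}

\begin{proof}
Adjoint functors induce homotopy equivalences of nerves, and diagonals preserve degreewise weak equivalences and finite products. So Lemma~\ref{special}(ii) shows that $Y_M$ is special.

Precomposition with the multilinear map $(T_i)\mapsto\prod T_i$ gives functors
\[
JM\big(\textstyle\bigwedge_i\bn_i\big)\longrightarrow JM((\bn_i)).
\]
They are natural in the $\bn_i$ and in bijections of $I$. They are compatible with the structure maps, since on both sides $y\sma t$ takes the value $y(T)$ on $T\times T'$ if $t\in T'$, and the value $0$ otherwise. They also commute with evaluation at singletons, so they are weak equivalences on all $H$-fixed points by Lemma~\ref{special}(ii). This gives the level equivalence. The rest follows from (S5) and Lemmas~\ref{flat} and~\ref{special}(i).
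\end{proof}

This proves the first sentence of Theorem~\ref{A}. A map is a \emph{stable equivalence} if $\bK_G$ takes it to one.

\begin{rem}\label{compare}
We relate $\bK_G$ to the machine of \cite{GMMO}; this is not used later. Let $J''A(\bn)$ be the category of multifunctors $D(\bn)\to UA$ that preserve $z$, and let $J'A(\bn)$ be the full subcategory of those that take all arrows to sums. By the proof of Lemma~\ref{special}, the evident maps $JUA\to J''A\leftarrow J'A$ are level equivalences.

Evaluation at singletons is a pseudomorphism from $J'A$ to the pseudoalgebra $\zeta_G^*\mathbb R_GA$ of \cite{GMMO}. Its constraints are the canonical isomorphisms between two sums of one family. Strictification gives natural level equivalences $J'A\leftarrow\mathrm{St}\,J'A\to\mathrm{St}\,\zeta_G^*\mathbb R_GA$. The Segal machine of \cite{GMMO} is equivalent to evaluation on spheres \cite{MMO}, so the two underlying functors are naturally stably equivalent.

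Operads and algebras in \cite{GMMO} may be internal to $G$-spaces. The singular complex of such an algebra is a simplicial algebra over the underlying discrete operad. Thus Theorem~\ref{K} gives a symmetric multifunctor in that generality as well.
\end{rem}

\subsection{The additive BPQ theorem}
Let $j\colon X\to M$ be a $G$-functor from a $G$-category to a summable $G$-multicategory. For $H\leq G$, consider the category of equivariant families $(x_s)$ in $X$ indexed by finite $H$-sets. Its morphisms are equivariant bijections of index sets together with equivariant families of morphisms. Say that $M$ is \emph{additively free on $X$} if, for each $H$, taking $H$-fixed sums of the $jx_s$ is an equivalence from this category to $M^H$. For example, $U\bO_+X$ is additively free on $X$.

The following is a form of the equivariant BPQ theorem of \cite{GM}. We prove it for our model using the filtration by cardinality, as in \cite{HO}.

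\begin{prop}\label{BPQ}
If $M$ is additively free on $X$, then the map $\Sigma^\infty_+NX\to\KS M$ is a stable equivalence.
\end{prop}

\begin{proof}
Let $Z(\bn)$ be the category of triples consisting of a finite set $S\subset\cU$, a family $(x_s)_{s\in S}$ in $X$, and a function $t\colon S\to\bn\setminus0$. Morphisms are bijections over $\bn$ together with morphisms in $X$. A based map acts by composing with $t$ and discarding the elements sent to $0$. Then $NZ$ is a special $\Gamma$-$G$-simplicial set.

Choose equivariantly a sum in $M$ for each nonempty $(S,(x_s))$, using identities for singletons. Send a triple to the system whose value at $T$ is the chosen sum over $t^{-1}T$, or $0$ if that set is empty. This defines a map $NZ\to Y_M$. It is a weak $G$-equivalence at $\mathbf1$, by hypothesis and Lemma~\ref{special}(i). Since both sides are special, $NZ(\bS)\to Y_M(\bS)$ is a level equivalence.

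Filter $Z$ by the sub-$\Gamma$-categories $Z_k$ where $|S|\leq k$. Let $E_k$ be the nerve of the chaotic category on the set of injections $\{1,\dots,k\}\to\cU$. Then
\[
(NZ_k/NZ_{k-1})(\bn)\cong(E_k)_+\sma_{\Sigma_k}(NX_+\sma\bn)^{\sma k}.
\]
The space $E_1$ is $G$-contractible. So a fixed point of $\cU$ gives a level equivalence $\Sigma^\infty_+NX\to NZ_1(\bS)$, through which our map factors. It remains to show that the quotients for $k\geq2$ give stably trivial spectra.

Filter the $\Sigma_k$-free simplicial set $E_k$ by skeleta. The subquotients are wedges of suspensions of spectra induced from $H$-spectra
\[
I\longmapsto(NX_+)^{\sma k}\sma S^{I\times\{1,\dots,k\}},
\]
where $H$ acts on $\{1,\dots,k\}$. The structure map along the free $H$-set $H$ is given by the diagonal $S^H\to S^{H\times\{1,\dots,k\}}$. The complement of the diagonal representation is a sum of $k-1$ regular representations, so it has a nonzero fixed vector. The diagonal is therefore $H$-null homotopic after realization. Thus all homotopy groups vanish, and (S2) completes the proof.
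\end{proof}

\section{Envelopes and the multiplicative BPQ theorem}\label{sec:env}

From now until Section~\ref{sec:operads}, $\oQ$ is $\Sigma$-free. We construct the envelope $\bE M$, which adds formal sums to a $\oQ$-algebra $M$. Its morphisms are those of the free permutative category on a multicategory \cite{EM2}. Its objects are chosen so that $\oO$ and $\oQ$ both act strictly.

\subsection{The construction of $\bE$}
Write $\oO_0$ and $\oQ_0$ for the operads of objects. For a $G$-set $X$, write $\oO_0X$ and $\oQ_0X$ for the free algebras on it. Both operads are $\Sigma$-free. So an element of either free algebra is an operation applied to a family whose index set is determined up to unique bijection.

Define increasing sequences of $G$-sets by $\mathsf A_0=\mathsf B_0=\emptyset$ and
\begin{align*}
\mathsf A_{r+1}&=\oO_0(X\sqcup\mathsf B_r)\setminus(X\sqcup\mathsf B_r\sqcup\{0\}),\\
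\mathsf B_{r+1}&=\oQ_0(X\sqcup\mathsf A_r)\setminus(X\sqcup\mathsf A_r).
\end{align*}
Let $\mathsf A$ and $\mathsf B$ be their unions and put $W=\{0\}\sqcup X\sqcup\mathsf A\sqcup\mathsf B$. Then
\[
W=\oO_0(X\sqcup\mathsf B)\qquad\text{and}\qquad W\setminus\{0\}=\oQ_0(X\sqcup\mathsf A).
\]
Thus $W$ is an $\oO_0$-algebra. It is also a $\oQ_0$-algebra if we let an operation take the value $0$ whenever an argument is $0$. By recursion on $r$, it is the free $G$-set on $X$ with two such structures. No distributive law is imposed.

Each $w\in W$ has an \emph{expansion}, which is a finite family $(w_s)_{s\in S(w)}$ in $\oQ_0X$. The expansion of $0$ is empty, and that of an element of $X$ is the element itself. On $\mathsf A$ and $\mathsf B$ we define it recursively by
\[
S\big(\theta(x;(w^i))\big)=\coprod_iS(w^i),\qquad S\big(q((w^i))\big)=\prod_iS(w^i).
\]
The entries are the $w^i_s$ in the first case and the $q((w^i_{s_i}))$ in the second. By the two descriptions of $W$ as a free algebra, these formulas hold for arbitrary $w^i\in W$, up to canonical bijections. The bijections are associative, unital, and equivariant. An element of $\oQ_0X\subset W$ is its own expansion.

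\begin{con}\label{E}
Let $M$ be a $\oQ$-algebra in $\bM$, not necessarily summable, with $\ob M=\oQ_0X$. The $G$-category $\bE M$ has object set $W$. A morphism $w\to w'$ is a function $\alpha\colon S(w)\to S(w')$ together with arrows $\phi_t\colon(w_s)_{s\in\alpha^{-1}t}\to w'_t$ of $M$, for $t\in S(w')$.

The operad $\oO$ acts on morphisms by disjoint union, its own morphisms acting by the canonical bijections. An arrow $(w^i)\to w'$ of $U\bE M$ is then a pair $(\alpha,(\phi_t))$ with $\alpha$ defined on $\coprod S(w^i)$. It is a sum exactly when $\alpha$ and all $\phi_t$ are invertible.

An object $q\in\oQ(k)$ acts on arrows by
\[
q\big((\alpha_1,(\phi_{1,t})),\dots,(\alpha_k,(\phi_{k,t}))\big)=\Big(\prod_j\alpha_j,\ \big(q(\phi_{1,t_1},\dots,\phi_{k,t_k})\big)\Big).
\]
A morphism $q\to q'$ acts by the identity of the index set and by its action on $M$. These maps are multilinear and preserve sums and $z$. They satisfy the axioms for an action because the action on $M$ does. By Lemma~\ref{U}, $\bE M$ is an object of $\sA$. The inclusion $\oQ_0X\subset W$ gives a map of $\oQ$-algebras $\iota\colon M\to U\bE M$.
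\end{con}

\begin{lem}\label{Euniv}
For $A\in\sA$, every map of $\oQ$-algebras $f\colon M\to UA$ extends uniquely along $\iota$ to a map $\bar f\colon\bE M\to A$ in $\sA_s$. If $M$ is summable, then $\iota$ is a weak equivalence. If $M$ is a category, then $U\bE M$ is additively free on $M$.
\end{lem}

\begin{proof}
On objects, $\bar f$ is given by the freeness of $W$. Define arrows $v_w\colon(fw_s)_{s\in S(w)}\to\bar fw$ recursively. Take the identity for $w\in X$, take $v_0=z$, and put
\[
v_{\theta(x;(w^i))}=u_x\circ(v_{w^i}),\qquad v_{q((w^i))}=q((v_{w^i})).
\]
Again these formulas then hold for arbitrary $w^i$. Each $v_w$ is a sum, since sums are closed under composition and are preserved by $q$ in each variable.

For an arrow $(\alpha,(\phi_t))\colon(w^i)\to w'$, let $\bar f(\alpha,(\phi_t))$ be the unique arrow such that
\[
\bar f(\alpha,(\phi_t))\circ(v_{w^i})=v_{w'}\circ(f\phi_t).
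\]
By uniqueness, $\bar f$ is a $G$-multifunctor that preserves the $u_x$ and commutes with the action of $\oQ$. Conversely, any strict extension takes the tautological sum $(w_s)\to w$ to $v_w$, by induction on $w$. It therefore satisfies the same equation.

If $M$ is summable, then $M^H\to(\bE M)^H$ has a left adjoint, which sends $w$ to an $H$-fixed sum of its expansion. If $M$ is a category, then every $\alpha$ is a bijection. Moreover, an equivariant family $(a_s)_{s\in S}$ is the expansion of the $H$-fixed object $\theta(x;(a_s))$, for any $x\in\oO(S)^H$. This proves the last claim.
\end{proof}

For an arbitrary $\oQ$-algebra $M$ in $\bM$, let $M^\flat$ have objects $\oQ_0(\ob M)$, with arrows pulled back along the action map to $\ob M$. It is a $\oQ$-algebra. The map of $\oQ$-algebras $M^\flat\to M$ is a $G$-equivalence, since the generators give an equivariant section. Thus $M\mapsto\bE M^\flat$ is a functor to $\sA_s$.

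\begin{proof}[Proof of Theorem~\ref{B}]
The composite $\Sigma^\infty_+NX^\flat\to\Sigma^\infty_+N\bE X^\flat\to\KS\bE X^\flat$ is a map of $N\oQ$-algebras. It is a stable equivalence by Lemma~\ref{Euniv} and Proposition~\ref{BPQ}. Both ends are flat, so we may apply $\bP$.

The generators $X\to X^\flat$ induce a strict $\oO$-map $\bO_+X\to\bE X^\flat$. It is an equivalence on all fixed categories, since both sides are additively free on $X$.
\end{proof}

\subsection{Strict maps, pseudomorphisms, and lax maps}

\begin{prop}\label{maps}
The functors $\sA_s\to\sA\to\sS$ become equivalences after inverting the weak equivalences. The same holds for simplicial objects.
\end{prop}

\begin{proof}
For $M\in\sS$ we have natural weak equivalences $M\leftarrow M^\flat\to U\bE M^\flat$. In particular, $\bE(-)^\flat$ preserves weak equivalences.

For $A\in\sA$, abbreviate $(UA)^\flat$ to $A^\flat$. The map $A^\flat\to UA$ extends to a strict map $\varepsilon\colon\bE A^\flat\to A$, which is a weak equivalence by two out of three. It is natural for maps in $\sA_s$, by uniqueness. Hence $\bE(-)^\flat$ is inverse to $\sA_s\to\sS$ after localization.

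To obtain naturality on $\sA$, we use a mapping path object $\tilde A$. Its objects are the triples $(w,a,v)$, where $w\in\bE A^\flat$ and $v\colon(\varepsilon w_s)_{s\in S(w)}\to a$ is a sum in $UA$. The operad $\oQ_0$ acts on all three entries, and $\oO_0$ acts by
\[
\theta\big(x;(w^i,a^i,v^i)\big)=\big(\theta(x;(w^i)),\ \theta(x;(a^i)),\ u_x\circ(v^i)\big).
\]
Morphisms are pulled back from $\bE A^\flat$ along the first projection. This makes $\tilde A$ an object of $\sA$.

The first projection has the equivariant section $w\mapsto(w,\varepsilon w,v_w)$, so it is a weak equivalence. The second projection extends to a strict map $\tilde A\to A$ by the universal property of the sums $v$. It restricts to $\varepsilon$ on the section, so it too is a weak equivalence.

A pseudomorphism preserves sums and $z$, so it acts on triples entrywise. Thus $\bE A^\flat\leftarrow\tilde A\to A$ is natural on $\sA$, and $\bE(-)^\flat$ is also inverse to $\sA_s\to\sA$. All of these zigzags can be applied degreewise.
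\end{proof}

\section{From simplicial algebras to algebras}\label{sec:real}

We need a geometric realization that takes values in categories and respects both addition and multiplication. We use Thomason's homotopy colimit \cite{Th79}, but over an indexing category with equivariant products. Homotopy colimits over a monoidal indexing category were used in a similar way for ring completion in \cite{BDRR}. The choice of category is guided by Grothendieck's theory of test categories.

\subsection{The functor $\bT$}
Let $\sI$ be the $G$-category whose objects are the finite subsets of $\cU$ equipped with a partial order having a least element. Its morphisms are all order-preserving maps. Every finite $H$-poset with a least element is isomorphic to an object of $\sI^H$. An injection $\mathbb N\to\cU^G$ embeds $\Delta$ in $\sI^G$.

Let $A\in s\sA_s$. For a finite poset $\Pi$, define a $G$-category $A(\Pi)$ by
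\[
N_pA(\Pi)=\Hom(N\Pi,N_pA_\bullet).
\]
It is a limit of the $A_n$ along strict maps, so it is an object of $\sA_s$. It is contravariant in $\Pi$, and $A([n])=A_n$.

\begin{con}\label{T}
Let $X$ be the $G$-set of pairs $(\Pi,a)$ with $\Pi\in\sI$ and $a\in\ob A(\Pi)$. For $e=q((\Pi_i,a_i)_i)\in\oQ_0X$, put
\[
\Pi(e)=\prod_i\Pi_i,\qquad a(e)=q((\mathrm{pr}_i^*a_i))\in A(\Pi(e)).
\]
The $G$-multicategory $\bT A$ has objects $\oQ_0X$. An arrow $(e_s)\to e$ consists of order-preserving maps $f_s\colon\Pi(e)\to\Pi(e_s)$ and an arrow $\psi\colon(f_s^*a(e_s))\to a(e)$ of $UA(\Pi(e))$.

We have canonical isomorphisms $\Pi(q(e_1,\dots,e_k))\cong\prod\Pi(e_i)$, under which $a(q(e_1,\dots,e_k))=q((\mathrm{pr}_i^*a(e_i)))$. Let $q$ send arrows $((f_{i,s})_{s\in S_i},\psi_i)$, $1\leq i\leq k$, to
\[
\Big(\big(\textstyle\prod_if_{i,s_i}\big)_{s\in\prod S_i},\ q((\mathrm{pr}_i^*\psi_i))\Big).
\]
A morphism $q\to q'$ acts by the identity of $\prod\Pi(e_i)$ and by its action on $A(\prod\Pi(e_i))$. Since all pullback functors are maps of $\oQ$-algebras, this makes $\bT A$ a $\oQ$-algebra, functorially in $A$.
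\end{con}

\begin{lem}\label{Thtpy}
The multicategory $\bT A$ is summable. The inclusion in $(\bT A)^H$ of the Grothendieck construction $\int_{\Delta^{\op}}A_\bullet^H$ is a weak equivalence. Hence $N(\bT A)^H$ is naturally weakly equivalent to $\diag NA_\bullet^H$.
\end{lem}

\begin{proof}
Let $(e_s)_{s\in S}$ be an $H$-equivariant family. Identify the $H$-poset $\prod\Pi(e_s)$ with an object $\Pi$ of $\sI^H$. For $x\in\oO(S)^H$, the object $a=\theta(x;(\mathrm{pr}_s^*a(e_s)))$ of $A(\Pi)$ is $H$-fixed, and so is the arrow
\[
((\mathrm{pr}_s),u_x)\colon(e_s)\longrightarrow(\Pi,a).
\]
It is a sum. Indeed, maps $f_s\colon\Pi'\to\Pi(e_s)$ amount to one map $f\colon\Pi'\to\Pi$, and $f^*u_x=u_x$ is a sum in $UA(\Pi')$.

Every $H$-fixed object of $\bT A$ is isomorphic in $(\bT A)^H$ to an $H$-fixed generator. So $(\bT A)^H$ is equivalent to the Grothendieck construction of $\Pi\mapsto A(\Pi)^H$ on $(\sI^H)^{\op}$. By \cite{Th79}, the nerve of a Grothendieck construction is the homotopy colimit of the nerves.

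It remains to see that $\Delta^{\op}\to(\sI^H)^{\op}$ is homotopy cofinal. The comma category at $\Pi$ is opposite to the category of simplices of $N(\Pi^H)$. It is contractible because the least element of $\Pi$ is $H$-fixed.
\end{proof}

\subsection{The comparison with constant objects}

\begin{prop}\label{const}
The functor $\mathrm{const}\colon\sA_s\to s\sA_s$ becomes an equivalence after inverting the weak equivalences.
\end{prop}

\begin{proof}
Define $A^{\Delta^n}\in s\sA_s$ by $(A^{\Delta^n})_m=A([m]\times[n])$. The full subalgebra of $\bT(A^{\Delta^n})$ generated by the pairs $([0],a)$ is $A_n^\flat$. We obtain a natural zigzag in $s\sS$,
\[
UA_\bullet\longleftarrow A_\bullet^\flat\longrightarrow\bT(A^{\Delta^\bullet})\longleftarrow\mathrm{const}\,\bT A.
\]
The first map is a degreewise weak equivalence.

For the other two, put $Z_p=N_pA_\bullet^H$. By Lemma~\ref{Thtpy}, these maps are obtained by realizing, in all variables, the maps
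\[
\Hom(\Delta^n,Z_p)\longrightarrow\Hom(\Delta^m\times\Delta^n,Z_p)\longleftarrow\Hom(\Delta^m,Z_p)
\]
induced by the projections. For fixed $p$ and $m$, the left map is the simplicial homotopy equivalence $Z_p\to Z_p^{\Delta^m}$. The right map is similar, with $n$ fixed. So both are weak equivalences.

Thus $\mathrm{const}\circ\bT\simeq U$ on $s\sA_s$. For $B\in\sA_s$, the weak equivalences $UB\leftarrow B^\flat\to\bT(\mathrm{const}\,B)$ show that $\bT\circ\mathrm{const}\simeq U$ on $\sA_s$. Both functors $U$ are equivalences after localization, by Proposition~\ref{maps}. Hence so is $\bT$, and then so is $\mathrm{const}$.
\end{proof}

\section{The proof that $\bK_G$ is an equivalence}\label{sec:equiv}

Put $\sD=\sD_{N\oQ}$, and let $\Phi\colon s\sA_s\to\sD$ be induced by $\KS$. By Proposition~\ref{D}(i), $\Phi A$ is the colimit of the $\Phi A_n$. We show that a connective algebra can be recovered from the maps into it out of the $K$-theory of free objects.

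\subsection{Free objects}
For a family $X$ of $G$-categories, let $\oQ X$ be the free $\oQ$-algebra in $G$-categories. Since $\oQ$ is $\Sigma$-free, $\ob\oQ X=\oQ_0(\ob X)$ and $N(\oQ X)=(N\oQ)(NX)$. Put $FX=\bE(\oQ X)$.

\begin{lem}\label{free}
The functor $F$ is left adjoint to the forgetful functor from $\sA_s$ to families of $G$-categories. The unit map exhibits $\Phi FX$ as the free object of $\sD$ on $\Sigma^\infty_+NX$.
\end{lem}

\begin{proof}
The first claim follows from Lemma~\ref{Euniv}. By that lemma and Proposition~\ref{BPQ}, the map of algebras $\Sigma^\infty_+N(\oQ X)\to\KS FX$ is a stable equivalence. Its source is the point-set free algebra on the flat family $\Sigma^\infty_+NX$, so Proposition~\ref{D}(ii) applies.
\end{proof}

A \emph{basic} family consists of $G/H\times[m]$ in one color $c$ and is empty in the others. Write $F_{c,H,m}$ for its image under $F$. Then
\[
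\sA_s(F_{c,H,m},A)=N_mA_c^H,\qquad\Map_\sD(\Phi F_{c,H,m},R)\simeq\Omega^\infty R_c^H.
\]
Let $\sT\subset\sA_s$ be the full subcategory on the $FX$ with $X$ a finite coproduct of basic families. It has finite coproducts, and $\Phi$ preserves them by Lemma~\ref{free}.

Let $\sY$ and $\PS(\sT)$ consist of the functors on $\sT^{\op}$ that preserve finite products, with values in sets and in spaces respectively. We use two standard facts. First, $\PS(\sT)$ is the localization of $s\sY$ at the objectwise weak equivalences \cite[5.5.9.1--5.5.9.3]{HTT}. Second, $\Phi|_\sT$ extends to a colimit-preserving functor $L\colon\PS(\sT)\to\sD$ \cite[5.5.8.15]{HTT}. Its right adjoint is $\nu R=\Map_\sD(\Phi(-),R)$.

Let $y\colon\sA_s\to\sY$ be the restricted Yoneda functor. Applying $\Phi$ to morphisms gives a natural map $yA\to\nu\Phi A$, with adjoint $LyA\to\Phi A$. Passing to colimits over $\Delta^{\op}$ defines these maps for $A\in s\sA_s$.

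\begin{lem}\label{y}
The functor $y\colon s\sA_s\to\PS(\sT)$ is a localization, and $LyA\to\Phi A$ is an equivalence for all $A\in s\sA_s$.
\end{lem}

\begin{proof}
Let $X=\coprod X_b$ be an arbitrary coproduct of basic families. Each simplex of $NFX$ involves only finitely many summands. So $yFX$ is the filtered colimit of the $yFX'$ over the finite subcoproducts $X'$. It is therefore the coproduct of the representables $yFX_b$, both in $\sY$ and in $\PS(\sT)$.

This has two consequences. The functor $y$ is bijective on maps out of $FX$. And, by Lemma~\ref{free}, $LyFX\to\Phi FX$ is an equivalence.

Evaluation at the $F_{c,H,m}$ is a functor from $\sY$ to families of sets. Its left adjoint takes values of the form $yFX$. The associated comonad resolution of $Y\in\sY$ is therefore the image under $y$ of a simplicial object of $\sA_s$, naturally in $Y$. Its augmentation is a simplicial homotopy equivalence at each $F_{c,H,m}$, hence at each object of $\sT$.

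Applying this degreewise and taking diagonals gives a functor $\rho\colon s\sY\to s\sA_s$ and a natural objectwise weak equivalence $y\rho Y\to Y$. For $Y=yA$, this is the image of a natural map $\rho yA\to A$. Thus $y$ and $\rho$ are inverse equivalences once we invert the objectwise weak equivalences and their preimages. This proves the first claim.

The map $\rho yA\to A$ is a weak equivalence on $N_m(-)^H$ for every $m$ and $H$. It is therefore a weak equivalence in $s\sA_s$, and $\Phi$ inverts it by Theorem~\ref{K}. So does $Ly$. Finally, $Ly\to\Phi$ is an equivalence on $\rho yA$, since it is one in each simplicial degree.
\end{proof}

In particular, $L$ takes values in the full subcategory $\sD_{\geq0}$ of connective algebras.

\subsection{The counit is an equivalence}

\begin{lem}\label{counit}
If $R\in\sD$ is connective, then the counit $L\nu R\to R$ is an equivalence. Moreover, $R\simeq\Phi A$ for some $A\in s\sA_s$ such that all of the maps $\diag NA_c^H\to\Omega^\infty(\Phi A)_c^H$ are equivalences.
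\end{lem}

\begin{proof}
By Lemma~\ref{y}, we can choose $A\in s\sA_s$ and an equivalence $yA\simeq\nu R$. The counit becomes a map $g\colon\Phi A\to R$ such that the composite $yA\to\nu\Phi A\to\nu R$ is this equivalence.

Fix $c$ and $H$. The maps $\Phi F_{c,H,m}\to\Phi F_{c,H,0}$ are equivalences. Hence the degeneracies $N_0(A_\bullet)_c^H\to N_m(A_\bullet)_c^H$ are weak equivalences, and so is the first map in
\[
N_0(A_\bullet)_c^H\longrightarrow\diag N(A_\bullet)_c^H\longrightarrow\Omega^\infty(\Phi A)_c^H\xrightarrow{\ g\ }\Omega^\infty R_c^H.
\]
By naturality of the unit map, the whole composite is the value of $yA\to\nu R$ at $F_{c,H,0}$. It is thus an equivalence.

The last two maps are homomorphisms on $\pi_0$, and their composite is bijective. Therefore the monoid $\pi_0\diag N(A_\bullet)_c^H$ is a group. The middle map is a group completion by Theorem~\ref{K}, so it is an equivalence. Then so is the last map. Since $\Phi A$ and $R$ are connective, $g$ is an equivalence.
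\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Lemma~\ref{counit}, $L\colon\PS(\sT)\to\sD_{\geq0}$ has a fully faithful right adjoint. It is therefore the localization at the maps that it inverts. By Lemma~\ref{y}, the same is true of $\Phi\simeq Ly\colon s\sA_s\to\sD_{\geq0}$.

The functors $\mathrm{const}\colon\sA_s\to s\sA_s$ and $\sA_s\to\sA$ commute with $\KS$. By Propositions~\ref{maps} and~\ref{const}, they become equivalences after inverting the weak equivalences, all of which are stable equivalences. Hence $\KS$ induces $\sA[\mathrm{st}^{-1}]\simeq\sD_{\geq0}$.

Lemma~\ref{flat} and Proposition~\ref{D}(iv) transport this to $\bK_G$ and orthogonal $G$-spectra. For the last assertion, take the object of Lemma~\ref{counit} and replace it by a weakly equivalent constant one, using Proposition~\ref{const}.
\end{proof}

By Proposition~\ref{maps}, the theorem also holds with $\sA$ replaced by $\sA_s$ or by $\sS$.

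\section{Changing the multiplicative operad}\label{sec:operads}

We now prove the corollary and Theorem~\ref{C}.

\begin{proof}[Proof of the corollary]
The map from $N\oP_G$ to the commutativity operad is a graph equivalence. Apply Theorem~\ref{A} with $\oO=\oQ=\oP_G$, and then Proposition~\ref{D}(iii) and (iv).
\end{proof}

The same argument reduces the first half of Theorem~\ref{C} to the following result.

\begin{prop}
Every operad $\oV$ of $G$-simplicial sets is connected by graph equivalences to the nerve of a $\Sigma$-free operad of $G$-categories.
\end{prop}

\begin{proof}
Replacing $\oV$ by $\oV\times N\oP_G$, we may assume that it is $\Sigma$-free. We adapt Construction~\ref{T}. For a nonempty finite poset $\Pi$, the sets $\Hom(N\Pi,\oV(n))$ form a $\Sigma$-free operad $\oV(\Pi)$. Let $X(n)$ be the $(G\times\Sigma_n)$-set of pairs $(\Pi,v)$ with $\Pi\in\sI$ and $v\in\oV(\Pi)(n)$, where $\Sigma_n$ acts only on $v$.

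The objects of $\bT\oV$ are the elements of the free operad on the symmetric sequence $X$. They are trees $e$ with labelled vertices, and they have no nontrivial automorphisms because $X$ is $\Sigma$-free. Let $\Pi(e)$ be the product of the posets at the vertices. Let $v(e)\in\oV(\Pi(e))$ be the composite of the pullbacks of the labels.

A morphism $e\to e'$ is a map $f\colon\Pi(e')\to\Pi(e)$ with $f^*v(e)=v(e')$. Operadic composition acts on morphisms by products. This is an operad of $G$-categories, and it is $\Sigma$-free since $\Sigma_n$ acts freely on the $v(e)$.

Let $\Gamma\leq G\times\Sigma_n$ be a graph subgroup with image $H$ in $G$. Every $\Gamma$-fixed object is isomorphic in $(\bT\oV)(n)^\Gamma$ to a fixed tree with one vertex. So this category is equivalent to the Grothendieck construction of $\Pi\mapsto\Hom(N\Pi,\oV(n))^\Gamma$ on $(\sI^H)^{\op}$. As in Lemma~\ref{Thtpy}, its nerve is naturally equivalent to $\oV(n)^\Gamma$.

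Let $\oV_p^\flat\subset\bT(\oV^{\Delta^p})$ be the full suboperad of trees whose posets are all $[0]$. The map $e\mapsto v(e)$ from $\oV_p^\flat$ to the discrete operad $\oV_p$ is an equivalence on $\Gamma$-fixed categories. The proof of Proposition~\ref{const} now shows that
\[
\oV_\bullet\longleftarrow\oV_\bullet^\flat\longrightarrow\bT(\oV^{\Delta^\bullet})\longleftarrow\mathrm{const}\,\bT\oV
\]
gives graph equivalences on applying $\diag N$.
\end{proof}

The second half of Theorem~\ref{C} follows from the next result, which shows that the sphere spectrum is not realized.

\begin{prop}
Let $G$ be trivial and let $A$ be a strictly commutative monoid in $\Mult(\oO)$. Then the unit $\bS\to\bK_GA$ sends the Hopf element $\eta$ to zero.
\end{prop}

\begin{proof}
Let $\mu$ be the product and $e$ the unit object, and choose a sum $u$ of $(e,e)$. Then $\mu(u,u)$ is a sum of four copies of $e$, indexed by $\{1,2\}^2$. By commutativity, it is invariant under exchanging the two coordinates. This exchange is a transposition of the four indices.

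Hence the strict map $\bO_+(*)\to A$ determined by $e$ sends a transposition in $\Sigma_4$ to an identity morphism. The unit factors through $\bS\simeq\bK_G\bO_+(*)$. There the loop given by a transposition represents $\eta$, after translation to the zero component.
\end{proof}

\section{Coherence axioms and model structures}\label{sec:deferred}

We supply the two proofs deferred from Section~\ref{sec:prelim}.

\subsection{The proof of Lemma~\ref{U}}
A $k$-ary morphism of $\Mult(\oO)$ is a functor $f$ that vanishes when any argument is zero, together with natural isomorphisms
\[
\delta_i\colon\theta\big(x;(f(\dots,a_s,\dots))\big)\longrightarrow f\big(\dots,\theta(x;(a_s)),\dots\big).
\]
These satisfy five axioms, listed in the section of \cite{GMMO} on coherence axioms for $\Mult(\oO)$. Every arrow of $UA_i$ has the form $g\circ u_x$ with $g$ unary. Define
\[
f(\dots,g\circ u_x,\dots)=f(\dots,g,\dots)\circ\delta_i\circ u_x.
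\]
Naturality of $\delta_i$ in $x$ says that this is independent of $x$. Naturality in the $a_s$ says that it respects precomposition with unary arrows. The equivariance, operadic identity, and operadic composition axioms then say exactly that $f$ is a multifunctor in the $i$th variable. The unit object axiom says that $f$ preserves $z$, and invertibility of $\delta_i$ says that it preserves sums.

Naturality of $\delta_i$ in the other variables is the interchange law when one of the two arrows is unary. The commutation axiom for $\delta_i$ and $\delta_j$ is the interchange law for a pair $u_x$, $u_{x'}$. Indeed, the pseudo-commutativity isomorphism in that axiom is the unique morphism of $\oO(S\times S')$ between the two operadic composites, and it is along this morphism that arrows of the target are identified. These cases generate all interchange laws.

Conversely, given a multilinear map that preserves sums and $z$, define $\delta_i$ by $\delta_i\circ u_x=f(\dots,u_x,\dots)$, and read the statements above backwards. Interchange with $z$ shows that $f$ takes the value $\mathrm{id}_0$ on any tuple of morphisms containing $\mathrm{id}_0$.

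Transformations are compatible with the $\delta_i$ exactly when they commute with the arrows $f(\dots,u_x,\dots)$. Composition in $\Mult(\oO)$ pastes the $\delta_i$, which corresponds to composing multilinear maps. Permutations act on both sides by relabelling. Finally, $\delta$ is the identity exactly when $f(u_x)=u_x$.\qed

\subsection{The proof of Proposition~\ref{D}}
Let $\Lambda=\prod_j\Sigma_{n_j}$. For a finite family $C=(C_j)$ of $G$-symmetric spectra, write $C^{\sma n}=\bigwedge_jC_j^{\sma n_j}$. Let $Z$ be a $(G\times\Lambda)$-spectrum and $P$ a $(G\times\Lambda)$-simplicial set, and consider
\[
P_+\sma_\Lambda(Z\sma C^{\sma n}).
\]

\begin{lem}\label{powers}
\begin{enumerate}[(a)]
\item If $\Lambda$ acts freely on $P$, this construction preserves stable equivalences between flat families $C$.
\item If $C$ is positive flat, it takes maps $P\to P'$ that are weak equivalences on the fixed points of all graph subgroups to level equivalences.
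\end{enumerate}
\end{lem}

\begin{proof}
For (a), filter $P$ by skeleta. The subquotients are wedges of suspensions of spectra $G_+\sma_H(Z\sma C^{\sma n})$, where $H$ acts through a graph subgroup. As an $H$-spectrum, $C^{\sma n}$ is then a smash product of norms of restrictions of the $C_j$. The claim follows from (S2) and (S3), after replacing $Z$ by a flat spectrum.

For (b), we first check that $\Lambda$ acts freely away from the basepoint on each $(Z\sma C^{\sma n})(I)$. The skeleton filtration of $C_j$ has semifree subquotients generated in positive levels. By (S1), it induces a filtration of $Z\sma C^{\sma n}$ by monomorphisms. A nonbase simplex of the associated graded at level $I$ determines one nonempty subset of $I$ for each smash factor of $C^{\sma n}$. These subsets are pairwise disjoint and $\Lambda$ permutes them, so the action is free.

Thus, for an $H$-set $I$, the simplicial set $(Z\sma C^{\sma n})(I)$ is built from $(H\times\Lambda)$-cells whose isotropy groups are graphs of homomorphisms $K\to\Lambda$. On such a cell the map in question is a suspension of $(H\times_KP)_+\to(H\times_KP')_+$, which is a weak $H$-equivalence. Now induct over the skeleta.
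\end{proof}

\begin{proof}[Proof of Proposition~\ref{D}]
We use the standard filtration of cell attachments \cite{EM1,WY}. Let $R$ be a $\oV$-algebra with enveloping objects $R[n]$, so that $R[0]=R$. Let $f\colon C\to C'$ be a map concentrated in one color, and let $R'$ be a pushout of $R$ along $\oV f$. Then $R[m]\to R'[m]$ is a countable composite of cobase changes of the maps
\[
R[m+n]\sma_{\Sigma_n}f^{\square n},\qquad n\geq1.
\]

Suppose that $f$ is an acyclic positive flat cofibration. These maps are monomorphisms by (S1), with quotients $R[m+n]\sma_{\Sigma_n}(C'/C)^{\sma n}$. The quotients are stably trivial: apply Lemma~\ref{powers}(b) to $N\oP_G(n)\to*$, and then apply part (a) to $*\to C'/C$. Hence the model structure of (S1) transfers to a combinatorial simplicial model structure on $\oV$-algebras. In particular, $\sD_\oV$ is presentable.

Cofibrant algebras are flat. Indeed, the enveloping objects of the initial algebra are suspension spectra. If $R[m+n]$ is flat and $f$ is a flat cofibration, then $R[m+n]\sma f^{\square n}$ is a flat cofibration. So is its quotient by $\Sigma_n$, because passage to orbits preserves monomorphisms and commutes with latching objects. Now induct over the cells and pass to retracts.

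The diagonal is strong symmetric monoidal, so it lifts to algebras. There it is left adjoint to $R\mapsto R^{\Delta^\bullet}$, so it is the geometric realization. It thus computes the homotopy colimit of a Reedy cofibrant simplicial algebra. By (S2) and the skeleton filtration, it preserves degreewise stable equivalences. Hence it always computes the homotopy colimit, both for algebras and for spectra. This proves (i), and it shows that the forgetful functor preserves geometric realizations.

The derived free functor is computed on positive flat families. The free algebra $\oV C$ is a wedge of terms $P_+\sma_\Lambda C^{\sma n}$, where $P$ is a simplicial set of operations of $\oV$. So (ii) follows from Lemma~\ref{powers}(a).

For (iii), both forgetful functors are conservative right adjoints that preserve geometric realizations. By Lemma~\ref{powers}(b), the comparison map between their derived free algebras is an equivalence. Restriction is therefore an equivalence, by \cite[4.7.3.16]{HA}.

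For (iv), the adjunction $(\bP,\bU)$ lifts to algebras. Cofibrant algebras are flat. So by (S4), $\bU$ and the composite of $\bP$ with cofibrant replacement preserve stable equivalences, and they are inverse up to natural zigzags of stable equivalences.
\end{proof}

\end{document}
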